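\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\HC}{\mathrm{H}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Critical exponents for orbital maximal functions]{The critical exponent of the orbital maximal function on simple Lie groups}
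\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple Lie group of real rank $r\geq 2$, let $K$ be a maximal compact subgroup and let $n=\dim G/K$. For all but two Lie algebras, we determine the exponents $p\leq 2$ for which the maximal function over all double cosets $KgK$, regular or not, is bounded on $L^p$ in every measure-preserving action. The critical exponent is $n/(n-r)$ unless the restricted root system has type $A$. In type $A$ it is independent of the rank, and equals $2$, $4/3$, $6/5$, $10/9$ over the real numbers, complex numbers, quaternions and octonions. The proof combines a stationary phase estimate that is uniform across the walls in both variables, an inequality for root systems, and a bilinear restriction estimate for matrices of rank one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Stein \cite{St76} proved that the spherical maximal function on $\R^n$, $n\geq3$, is bounded on $L^p$ exactly when $p>n/(n-1)$. On a symmetric space of rank $r$, the orbits of the stabilizer of a point form a family with $r$ parameters, and their dimension drops on the walls of the Weyl chamber. This paper finds the analogue of Stein's exponent for the whole family.

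\subsection{Notations}
Let $G=KAN$ be a connected simple Lie group with finite center and real rank $r\geq2$. Let $\fg=\mathfrak k+\fp$ be the Cartan decomposition and $\HC:G\to\fa$ the Iwasawa projection. Put $X=G/K$, $o=eK$ and $n=\dim X$. We identify $\fa^*$ with $\fa$ by the Killing form. Let $\Sigma$ be the restricted root system, with multiplicities $m_\alpha$, Weyl group $W$ and half sum $\rho$. Let $\omega_1,\dots,\omega_r$ be the basis dual to the simple roots, and let $\partial_i$ be differentiation along $\omega_i$. We write $H=\sum x_i\omega_i$ and call $H$ dominant if all $x_i\geq0$.

If $\Sigma$ has type $A_r$, all multiplicities equal one number $m\in\{1,2,4,8\}$. The corresponding Lie algebras are $\mathfrak{sl}(r+1,\F)$ for $\F=\R,\mathbb C,\mathbb H$, and $\mathfrak e_{6(-26)}$.

By an action we mean a measure-preserving right action of $G$ on a standard $\sigma$-finite space $(Y,\mu)$. Put $\pi(g)f(y)=f(yg)$ and
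\[
\sigma_gf(y)=\int_K\int_Kf(ykgk')\,dk\,dk',\qquad \cM f=\sup_{g\in G}|\sigma_gf|.
\]
Let $\cE$ be the projection onto the $G$-invariant functions. If $Y=G$ and $f$ is a function on $X$, then $\sigma_gf(x)$ is the average of $f$ over an orbit of the stabilizer of $x$. Implicit constants never depend on the action.

\subsection{Main result}
Define
\[
p_G=\begin{cases}
n/(n-r)&\text{if $\Sigma$ is not of type $A$},\\
(m+2)/(m+1)&\text{if $\Sigma$ is of type $A$ and $m\geq2$},\\
2&\text{if $\Sigma$ is of type $A$ and $m=1$}.
\end{cases}
\]

\begin{theorem}\label{main}
Suppose that $\fg$ is neither $\mathfrak{so}^*(12)$ nor $\mathfrak e_{7(-25)}$, and let $1\leq p\leq2$.
\begin{enumerate}
\item If $p>p_G$, then $\|\cM f\|_p\lesssim_p\|f\|_p$ in every action.
\item If $p\leq p_G$, there is a compactly supported $f\in L^p(X)$, $f\geq0$, such that $\cM f=\infty$ on a nonempty open set.
\end{enumerate}
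\end{theorem}

For example, the critical exponent is $1+1/r$ for $\mathrm{Sp}(2r,\R)$, while it is $4/3$ for $\mathrm{SL}(r+1,\mathbb C)$ in every rank $r\geq 2$. The proof also gives a pointwise ergodic theorem in which $g$ may tend to infinity in any manner.

\begin{theorem}\label{erg}
Let $G$ be as in Theorem \ref{main} with $p_G<2$, and let $p_G<p<\infty$. There is $\delta>0$ such that in every action
\[
\Big\|\sup_{d(go,o)\geq R}|\sigma_gf-\cE f|\Big\|_p\lesssim_p e^{-\delta R}\|f\|_p,\qquad R\geq0.
\]
In particular, $\sigma_gf\to\cE f$ almost everywhere as $g\to\infty$.
\end{theorem}

Two matters are not settled here. For $\mathfrak{so}^*(12)$ and $\mathfrak e_{7(-25)}$ we prove the positive statements for $p>8/7$ and $p>12/11$ respectively, and the negative one for $p\leq10/9$ and $p\leq18/17$. For $\mathrm{SL}(r+1,\R)$, Theorem \ref{main} excludes every $p\leq2$, and we do not treat $p>2$, which corresponds to Bourgain's circular maximal theorem \cite{Bo}.

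\subsection{Strategy}
On $L^2$, the operator $\sigma_g$ acts through the spherical functions
\[
\varphi_\lambda(g)=\int_Ke^{(\lambda-\rho)\HC(gk)}dk.
\]
We need to control this integral when $g$ and $\lambda$ approach the walls simultaneously. For $\mathrm{SL}(3,\R)$ and bounded $g$, this was done by Li \cite{Li}. His idea is to differentiate the phase along vector fields generated by the group. The small root factors then come out of the derivative, and what remains does not degenerate.

We use this idea with different vector fields. In place of invariant fields on $K$, we take one field from the action of $A$ on the flag manifold, a flow studied by Duistermaat, Kolk and Varadarajan \cite{DKV}. For a suitable choice, the derivative of the phase is comparable to $\sum x_it_jq_{ij}$ averaged along a trajectory. Here $x_i$ and $t_j$ are the simple roots of the two variables, and the functions $q_{ij}\geq0$ contain no parameters. Thus both sets of roots are extracted at once, in any rank.

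Next we decompose $\sigma_{\exp H}$ in the frequency variable dual to $H$. The supremum over $H$ costs the volume of a convex body, and the roots supply the decay. An inequality for root systems compares the two and gives $n/(n-r)$.

In type $A$ one configuration violates the inequality that is needed. There we realize $X$ as a hypersurface in a space of Hermitian matrices, where the bad frequencies are the matrices of rank one. The $L^4$ norm on $X$ of a function with such frequencies is controlled by its $L^4$ norm in the ambient space. We estimate the latter by a bilinear argument.

\subsection{Relevant results}
For real rank one, see Nevo and Stein \cite{NS} and Ionescu \cite{Io}. In higher rank, Margulis, Nevo and Stein \cite{MNS} treat absolutely continuous radial averages. The closest earlier work is that of Cowling and Nevo \cite{CN}, who treat the singular averages $\sigma_{\exp tH}$ for complex $G$ along a fixed regular ray. The subject is surveyed in \cite{Ne}. We know of no simple group of higher rank for which the critical exponent of $\cM$ appears in the literature.

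Uniform bounds for $\varphi_\lambda$ with regular spectral parameter are due to Marshall \cite{Ma}; see also \cite{HHH}. For complex groups, bounds across all walls were proved by Brumley, Marshall, Matz and Peterson \cite{BMMP} and by Li and Zhang \cite{LZ}. We need an expansion with derivative bounds on the whole chamber, and prove it directly.

The case $U'=\fa$ of Lemma \ref{roots}(2) is an inequality of Clerc \cite[Proposition 6.2]{Cl}. Our interpolation scheme is a version with several parameters of the one in \cite{RdF}, and the summation over small scales is the bootstrap of Nagel, Stein and Wainger \cite{NSW}. Section \ref{typeA} uses the Whitney decomposition of Tao, Vargas and Vega \cite{TVV} and a convolution estimate of the kind used by Klainerman and Machedon \cite{KM}.

\subsection{Organization of the paper}
Section 2 contains the inequalities for root systems. Section 3 studies the phase, and Section 4 derives the expansion of $\varphi_\lambda$. Section 5 proves the positive results, assuming one estimate in type $A$, which is proved in Section 6. Section 7 gives the counterexamples.

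\section{Tools from root systems}

From here to the end of Section 6 we exclude $\fg=\mathfrak{sl}(r+1,\R)$. Define $\theta>1$ by $p_G=1+1/\theta$, except that $\theta=7$ for $\mathfrak{so}^*(12)$ and $\theta=11$ for $\mathfrak e_{7(-25)}$.

For subspaces $U,U'\subseteq\fa$, let $\Sigma(U,U')$ be the set of positive roots that vanish identically on neither of them. Let $m(U,U')$ be their number with multiplicity, and let $\rk(U,U')$ be the rank of the inner product on $U\times U'$.

\begin{lemma}\label{roots}
Let $U,U'\neq0$.
\begin{enumerate}
\item $\Sigma(U,U')$ is not empty.
\item If $\Sigma$ is not of type $A$, then $m(U,U')\geq\theta\rk(U,U')$.
\item In type $A$ the same inequality holds unless $\Sigma(U,U')$ has exactly one element. In that case $U,U'$ are non-orthogonal lines, and $U$ is $W$-conjugate to $\R\omega_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The span of the roots that do not vanish on $U$ is stable under every reflection, so it is $\fa$. This proves (1). Put $\ell=\rk(U,U')$.

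For (2), observe that every orthogonal basis has at least $\ell$ members vanishing on neither subspace. The systems $E_7,E_8,G_2$ contain an orthogonal basis, which for $G_2$ has one root of each length, and their multiplicities are constant. Averaging over $W$ proves (2) for them.

For $E_6$ we must find $6\ell$ roots. The roots vanishing on $U$ form a parabolic subsystem of rank at most $6-\ell$, and likewise for $U'$. For $\ell=2,\dots,6$ such a subsystem has at most $12,6,3,1,0$ positive roots out of $36$, which suffices. For $\ell=1$, enlarge both subsystems to maximal ones. These have types $D_5$, $A_5$, $A_4A_1$, $A_2^2A_1$, with $20,15,11,7$ positive roots. Hence we are done unless one of them has type $D_5$. That one is the kernel of a minuscule coweight, which equals $1$ on $16$ roots. On each component of the other subsystem this coweight is zero or minuscule. So the other subsystem contains at most $10,9,7,5$ of the $16$ roots, according to its type, and at least $6$ remain.

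Next we count the roots $e_i\pm e_j$ of $D_r$, $r\geq2$. Let $b_i=e_i|_U\otimes e_i|_{U'}$. The pair $\{i,j\}$ contributes at least $\rk(b_i+b_j)$ roots. By the Cauchy--Binet formula there is a set $I$ of $\ell$ indices such that the $e_i$, $i\in I$, are independent on both subspaces. Suppose $\ell\geq2$. Each pair in $I$ contributes $2$. For $j\notin I$, the pairs $\{i,j\}$ with $i\in I$ contribute at least $\ell$ in total: if one contributes nothing, each of the others contributes $2$. This gives $\ell(r-1)$ roots.

If $\ell=1$, shrink $U,U'$ to lines, so that the $b_i$ are real numbers with nonzero sum. Say $b_1\neq0$, and let $a,a'$ count the $b_i$ equal to $b_1,-b_1$. If $a+a'<r$, we get at least $(a+a')(r-a-a')\geq r-1$ roots. Otherwise $a\neq a'$ and we get at least $\binom a2+\binom{a'}2$ roots. This is at least $r-1$ unless $r=3$ and $\{a,a'\}=\{1,2\}$.

This settles $D_r$ for $r\geq4$, and $F_4$, which is a union of two systems $D_4$. For $B_r,C_r,BC_r$ put $m'=m_{e_1-e_2}$ and $m''=m_{e_1}+m_{2e_1}$, so that $(n-r)/r=(r-1)m'+m''$. At least $\ell$ of the $e_i$ vanish on neither subspace, so only the exceptional case with $r=3$ remains. There all $b_i$ are nonzero and $m(U,U')\geq m'+3m''$. This is at least $2m'+m''$ unless $m'>2m''$. By the tables in \cite[Chapter X]{He}, that happens only for $\mathfrak{so}^*(12)$ and $\mathfrak e_{7(-25)}$, where $(m',m'')=(4,1),(8,1)$ and $m'+3m''=\theta$.

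For (3), put two indices $i,j\in\{1,\dots,r+1\}$ in the same row if $e_i-e_j$ vanishes on $U$, and in the same column if it vanishes on $U'$. We are counting pairs in different rows and different columns. The matrix $(n_{ab})$ of cell sizes has rank at least $\ell+1$, so some $\ell+1$ indices lie in distinct rows and columns. For $\ell\geq2$ this gives $m(U,U')\geq m\binom{\ell+1}2\geq(m+1)\ell$. For $\ell\leq1$, two pairs suffice.

Suppose there is only one pair. An index in a third row or column would produce another, so there are two rows and two columns, and $U,U'$ are lines. From $n_{11}n_{22}+n_{12}n_{21}=1$ we see that some row is a singleton. Finally, $\ip u{u'}=2\sum_{\alpha>0}m_\alpha\alpha(u)\alpha(u')$ has exactly one nonzero term for nonzero $u\in U$, $u'\in U'$.
\end{proof}

For $h,t\in[0,\infty)^r$ and $w\in W$, put $h_\alpha=\max\{h_i:\alpha(\omega_i)\neq0\}$, define $t_\alpha$ likewise, and set
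\[
\Omega_w(h,t)=\prod_{\alpha>0}(1+h_\alpha t_{w^{-1}\alpha})^{m_\alpha}.
\]
For $s>0$, let $U_s$ be spanned by the $\omega_i$ with $h_i>s$, and $U_s'$ by the $w\omega_j$ with $t_j>1/s$. We call $(h,t,w)$ \emph{critical} if $\Sigma$ has type $A$ and $\Sigma(U_s,U_s')$ has exactly one element for some $s$.

\begin{lemma}\label{minor}
If $(h,t,w)$ is not critical, every minor of the matrix $(h_it_j\ip{\omega_i}{w\omega_j})$ is $O(\Omega_w(h,t)^{1/\theta})$.
\end{lemma}

\begin{proof}
Consider a nonzero minor with rows $i_1,\dots,i_\ell$ and columns $j_1,\dots,j_\ell$. Deleting a row or column lowers the rank by at most one, so
\[
\rk(U_s,U'_s)\geq\sum_{b=1}^\ell\big(1_{\{s<h_{i_b}\}}+1_{\{s>1/t_{j_b}\}}-1\big).
\]
The integral of the right side against $ds/s$ is $\sum_b\log(h_{i_b}t_{j_b})$. On the other hand,
\[
\int_0^\infty m(U_s,U_s')\frac{ds}s=\sum_{\alpha>0}m_\alpha\log^+(h_\alpha t_{w^{-1}\alpha})\leq\log\Omega_w(h,t).
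\]
Now apply Lemma \ref{roots}.
\end{proof}

\section{Properties of the phase function}

Let $H\cdot k$ be the $K$-component of $e^Hk$. This is an action of $\fa$ on $K$, so each $V\in\fa$ defines a vector field on $K$, again denoted by $V$. Put
\[
F_j(H,k)=\ip{\omega_j}{\HC(e^Hk)},\qquad q_{ij}(k)=\|[\omega_i,\Ad(k)\omega_j]\|^2,
\]
and let $B^j_k$ be the Hessian of $F_j(\cdot,k)$ at $0$. We have the cocycle identity
\begin{equation}\label{coc}
F_j(H+H',k)=F_j(H',H\cdot k)+F_j(H,k).
\end{equation}

Let $P_j$ be the maximal parabolic subgroup attached to $\omega_j$. Let $v_j\in\bigwedge\fg$ be a unit vector spanning the top exterior power of its nilradical. The stabilizer of $\R v_j$ is $P_j$, and $v_j$ has weight $n_j\omega_j$ with $n_j>0$. Let $p_\beta(k)$ be the squared norm of the component of $kv_j$ of weight $\beta$. Then $\sum p_\beta=1$ and
\begin{equation}\label{cum}
2n_jF_j(H,k)=\log\|e^Hkv_j\|^2=\log\sum_\beta p_\beta(k)e^{2\beta(H)}.
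\end{equation}
In particular, every derivative of $F_j$ in $H$ of positive order is bounded.

\begin{lemma}\label{phase}
The following hold uniformly in $k$.
\begin{enumerate}
\item $B_k^j(H,H)\asymp\sum_ix_i^2q_{ij}(k)$ for dominant $H$.
\item $|\partial_i\partial^\gamma F_j(H,k)|\lesssim_\gamma q_{ij}(H\cdot k)$ for $|\gamma|\geq1$ and all $H$.
\item $p_{n_jw\omega_j}(k)\,|\partial_iF_j(0,k)-\ip{\omega_i}{w\omega_j}|\lesssim q_{ij}(k)$ for $w\in W$.
\item $F_j(H,k)+F_j(-H,k)\gtrsim\log\big(1+(\cosh2x_i-1)q_{ij}(k)\big)$ for dominant $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $\beta$ as a random weight with law $(p_\beta)$. By \eqref{cum}, $B_k^j(H,H)$ is a constant times the variance of $\beta(H)$. This variance is the squared distance from $H'v_j$ to $\R v_j$, where $H'=\Ad(k^{-1})H$. As a quadratic form in $H'\in\fp$, it has the same kernel $\fp\cap\Lie P_j$ as $\|[H',\omega_j]\|^2$. Let $Z_\alpha$ be the component of $\Ad(k)\omega_j$ in $\fg_\alpha+\fg_{-\alpha}$. It follows that $B^j_k(H,H)\asymp\sum_{\alpha>0}\alpha(H)^2\|Z_\alpha\|^2$. For dominant $H$ we have $\alpha(H)^2\asymp\sum x_i^2\alpha(\omega_i)^2$, which gives (1).

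The variable $\beta(\omega_i)/n_j$ takes values in a fixed finite set. If it equals $c$ with probability $\kappa$, then $\kappa(1-\kappa)\lesssim q_{ij}(k)$ by (1). By \eqref{cum}, the function $\partial_iF_j(\cdot,k)-c$ and all its derivatives are $O(1-\kappa)$ at $0$. The choice $c=\ip{\omega_i}{w\omega_j}$ gives (3). The most probable value $c$ gives (2) at $H=0$, and \eqref{coc} gives it for all $H$.

Finally, $n_j\ip{H'}{\Ad(k)\omega_j}=\ip{H'kv_j}{kv_j}$ for $H'\in\fp$. Hence $\|Z_\alpha\|^2\lesssim\sum_\beta p_\beta p_{\beta+\alpha}$. We also have
\[
e^{2n_j(F_j(H,k)+F_j(-H,k))}=1+\sum_{\beta,\beta'}p_\beta p_{\beta'}\big(\cosh2(\beta-\beta')(H)-1\big).
\]
Keep the terms in which $\beta-\beta'$ is a positive root not vanishing on $\omega_i$. Such a root is at least $x_i$ on $H$, and (4) follows.
\end{proof}

The next lemma provides the vector field that extracts all the factors $x_i$.

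\begin{lemma}\label{field}
For each dominant $H$ there is $V\in\fa$ with $|V|\lesssim1$ such that
\[
B^j_k(H,V)\asymp\sum_ix_iq_{ij}(k)\quad\text{for all $j$ and $k$}.
\]
\end{lemma}

\begin{proof}
Discard the indices with $x_i=0$ and relabel the others so that $x_1\geq x_2\geq\cdots$. For a small constant $\delta$, put $V=\sum c_i\omega_i$ with $c_1=1$ and $c_{i+1}=c_i\max(x_{i+1}/x_i,\delta)$. Cut the indices into blocks wherever $x_{i+1}<\delta x_i$.

Within a block, $c_i$ is proportional to $x_i$. By Lemma \ref{phase}(1), the diagonal blocks contribute an amount comparable to $\sum x_ic_iq_{ij}$, with constants independent of $\delta$. If $i<l$ lie in different blocks, then $x_ic_l+x_lc_i\leq2\delta x_ic_i$, while $|B_k^j(\omega_i,\omega_l)|\lesssim q_{ij}$ by Lemma \ref{phase}(2). These terms are absorbed for a fixed small $\delta$. Since $\delta^r\leq c_i\leq1$, the lemma follows.
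\end{proof}

\section{Estimates for oscillatory integrals}

Write the parameter of a positive definite spherical function as $\lambda=\lambda_R+\iu\nu$, with $\nu=\sum t_j\omega_j$ dominant. Then $|\lambda_R|\leq|\rho|$. Let $P$ be the standard parabolic subgroup whose Levi factor $L$ is the centralizer of $\nu$. We use two known facts.

First, an irreducible unitary representation with this parameter is unitarily induced from $L$ (\cite[Theorem 16.10]{Kn}, \cite[Theorem 7.1]{ALTV}). Thus the spherical function $\varphi^L_{\lambda_R}$ of $L$ is positive definite, and so is bounded by $1$. Second, since $r\geq2$, all positive definite $\varphi_\lambda\not\equiv1$ satisfy $|\varphi_\lambda(e^H)|\lesssim e^{-c|H|}$ with uniform constants and $c>0$ \cite{Co}.

\begin{proposition}\label{symbol}
There is $c>0$ such that every positive definite $\varphi_\lambda\not\equiv1$ can be written as
\[
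\varphi_\lambda(e^{2H})=\sum_{w\in W}e^{2\iu\ip{w\nu}H}a_w(H),
\]
with the following bounds. If $T\geq1$, $H$ is dominant and $h_i=\max(T^{-1},\min(1,x_i))$, then
\[
h_1^{\gamma_1}\cdots h_r^{\gamma_r}|\partial^\gamma a_w(H)|\lesssim_\gamma(1+|\nu|/T)^{C_\gamma}e^{-c|H|}\,\Omega_w(h,t)^{-1/2}.
\]
\end{proposition}

\begin{proof}
The substitution $k\mapsto(-H)\cdot k$ in the integral formula gives
\begin{equation}\label{sym}
\varphi_\lambda(e^{2H})=\int_K\cW e^{\iu F}dk,\qquad F=\sum_jt_j\big(F_j(H,k)-F_j(-H,k)\big),
\end{equation}
where $\log\cW=(\lambda_R-\rho)\HC(e^Hk)-(\lambda_R+\rho)\HC(e^{-H}k)$. Let $\mathfrak u_w$ be the sum of the $\fg_\alpha$ with $\alpha(w\nu)<0$. The open cells $\exp(\mathfrak u_w)wP$ cover $G/P=K/(K\cap L)$. Fix a smooth partition of unity $\vartheta_w$ subordinate to them, and put
\[
a_w(H)=\int_K\vartheta_w\cW e^{\iu\Psi}dk,\qquad\Psi=F-2\ip{w\nu}H.
\]

\emph{Step 1: integration by parts.} Fix $H$, take $V$ from Lemma \ref{field}, and put
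\[
\Lambda=1+|H|+|\nu|/T,\qquad D(k)=\sum_{i,j}x_it_j\int_{-1}^1q_{ij}(sH\cdot k)\,ds.
\]
By \eqref{coc} and Lemma \ref{field},
\[
VF=\sum_jt_j\int_{-1}^1B^j_{sH\cdot k}(H,V)\,ds\asymp D.
\]
On derivatives of $F_j$ of positive order, the vector field $V$ acts as differentiation in $H$ along $V$. Hence $|V^NF|\lesssim_ND$ for $N\geq1$, by Lemma \ref{phase}(2). The function $\psi(s)=\partial_i^2F_j(sH,k)\asymp q_{ij}(sH\cdot k)$ satisfies $|\psi'|\lesssim|H|\psi$. Since $h_i\leq x_i+1/T$, it follows that
\begin{equation}\label{pt}
h_it_jq_{ij}(sH\cdot k)\lesssim\Lambda(1+D(k)),\qquad|s|\leq1.
\end{equation}

Say that a function $u$ has order $b$ if $|V^Nu|\lesssim_N\Lambda^{C_N}(1+D)^b$ on the support of $\vartheta_w$ for all $N\geq0$. For $|\gamma|\geq1$, the function $h^\gamma\partial^\gamma\Psi$ has order $1$. Indeed,
\[
h_i\partial_i\Psi=\sum_jh_it_j\big((\partial_iF_j)(H,k)+(\partial_iF_j)(-H,k)-2\ip{\omega_i}{w\omega_j}\big)
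\]
is controlled by Lemma \ref{phase}(2),(3) and \eqref{pt}, and its derivatives are controlled by Lemma \ref{phase}(2) and \eqref{pt}. Here $p_{n_jw\omega_j}$ is bounded below on the support whenever $t_j>0$. All derivatives of $\log\cW$ of positive order, in $H$ and along $V$, are bounded.

The operator $(1+VF)^{-1}(1-\iu V)$ fixes $e^{\iu\Psi}$. Its transpose maps $\cW u$ to $\cW u'$, where the order of $u'$ is lower by one. Therefore, for every $N$,
\begin{equation}\label{ibp}
|h^\gamma\partial^\gamma a_w(H)|\lesssim\Lambda^{C}\int_{\operatorname{supp}\vartheta_w}(1+D)^{-N}\cW\,dk,
\end{equation}
with $C$ depending on $\gamma$ and $N$. If $\nu=0$, the integral is at most $\varphi_\lambda(e^{2H})$, and the second fact above finishes the proof. Assume $\nu\neq0$.

\emph{Step 2: removal of $\lambda_R$.} Both $D$ and $\vartheta_w$ are right invariant under $K\cap L$. By the substitution used for \eqref{sym}, now in $L$, the average of $\cW$ over $k(K\cap L)$ is a value of $\varphi^L_{\lambda_R}$ times
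\[
\exp\big(-(\rho-\rho_L)(\HC(e^Hk)+\HC(e^{-H}k))\big).
\]
Here $\rho-\rho_L$ is a positive combination of the $\omega_j$ with $t_j>0$. Let $t_{j_0}$ be the largest $t_j$, and put $b=F_{j_0}(H,k)+F_{j_0}(-H,k)$. By Lemma \ref{phase}(4), we may replace $\cW$ in \eqref{ibp} by $e^{-c_0b}$ for a constant $c_0>0$.

\emph{Step 3: the volume.} Use the coordinates $kP=\exp(\xi)wP$, where $\xi$ ranges over a bounded subset of $\mathfrak u_w$. If $t_j>0$, then $q_{ij}(k)^{1/2}$ is comparable to the distance from $\Ad(k^{-1})\omega_i$ to $\Lie P_j$, and hence to the distance from $e^{-\ad\xi}\omega_i$ to $\Ad(w)\Lie P_j$.

For each root $\alpha$ of $\mathfrak u_w$, choose indices $i,j$ that realize the maxima $h_\alpha$ and $t_{w^{-1}\alpha}$. Let $u_\alpha$ be the $\fg_\alpha$-component of $e^{-\ad\xi}\omega_i$. Then $|u_\alpha|^2\lesssim q_{ij}(k)$, because $\alpha(w\omega_j)<0$. Moreover, $u_\alpha$ is $\alpha(\omega_i)\xi_\alpha$ plus a polynomial in the $\xi_{\alpha'}$ with $|\alpha'(w\nu)|<|\alpha(w\nu)|$. So $\xi\mapsto(u_\alpha)$ is a triangular change of variables with constant Jacobian. By \eqref{pt},
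\[
1+\sum_\alpha h_\alpha t_{w^{-1}\alpha}|u_\alpha|^2\lesssim\Lambda(1+D).
\]
Integration in each $u_\alpha$ shows that \eqref{ibp} is $O(\Lambda^C\Omega_w(h,t)^{-1/2})$.

\emph{Step 4: exponential decay.} Suppose that the largest coordinate $x_{i_0}$ is at least $1$. By Lemma \ref{roots}(1), some root $\alpha$ of $\mathfrak u_w$ vanishes on neither $\omega_{i_0}$ nor $w\omega_{j_0}$. In Step 3 choose the indices $i_0,j_0$ for this root. With $M=e^{2x_{i_0}}$, Lemma \ref{phase}(4) gives $b\gtrsim\log(1+M|u_\alpha|^2)$. Taylor's formula and Lemma \ref{phase}(1) give $t_{j_0}b\lesssim|H|D$. Hence the integral in $u_\alpha$ may be replaced by
\[
\int_{|u|\lesssim1}\big(1+t_{j_0}\log(1+M|u|^2)\big)^{-N}(1+M|u|^2)^{-c_1}du\lesssim M^{-c_1}(1+t_{j_0})^{-m_\alpha/2},
\]
where $0<c_1<1/2$ is fixed. The inequality follows by splitting at $M|u|^2=1$. The factor $M^{-c_1}$ absorbs the powers of $|H|$ in $\Lambda$.
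\end{proof}

\section{Estimates for maximal functions}

\subsection{Setting}
We may assume that $f$ is $K$-invariant, and we write $\sigma_H$ for $\sigma_{\exp2H}$. On the $K$-invariant part of $L^2(Y)$, the bi-$K$-invariant measures are simultaneously diagonalized over the positive definite spherical functions.

The heat kernel of $X$ defines a symmetric diffusion semigroup $e^{s\Delta}$ on $K$-invariant functions. For dyadic $T\geq1$ put $\mathcal P_T=e^{\Delta/T^2}$ and $R_T=(I-\mathcal P_T^2)^3$. Define
\[
Q_1=\mathcal P_1(I-\cE),\qquad Q_T=\mathcal P_T(I-\mathcal P_T)^2\quad(T\geq2).
\]
For $T\geq2$ we have $R_{T/2}-R_T=Q_T\tilde Q_T$, where $\tilde Q_T$ is a fixed polynomial in $\mathcal P_T$ divisible by $\mathcal P_T(I-\mathcal P_T)$. Likewise $(I-R_1)(I-\cE)=Q_1\tilde Q_1$ with $\tilde Q_1$ a polynomial in $\mathcal P_1$. Stein's maximal theorem and $g$-function estimate \cite{St70} give
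\begin{equation}\label{LP}
\big\|\sup_{s>0}e^{s\Delta}|f|\big\|_p+\Big\|\Big(\sum_T|\tilde Q_Tf|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p,\qquad1<p<\infty.
\end{equation}
By the Gaussian bounds for small time \cite{Ro}, a derivative of order $l$ of the kernel of $\mathcal P_T$ has $L^1$ norm $O(T^l)$. Its $L^1$ norm outside the ball of radius $a/T$ is $O(T^le^{-a})$.

The multiplier $\hat Q_T(\lambda)$ vanishes at the trivial representation and is $O\big(T^{-4}(1+|\nu|)^4e^{-|\nu|^2/T^2}\big)$. Thus for $1/T\leq h\leq1$, $b\leq4$ and any $C$,
\begin{equation}\label{mult}
|\hat Q_T(\lambda)|(1+|\nu|/T)^C(1+h|\nu|)^{-b}\lesssim(Th)^{-b}.
\end{equation}

\subsection{Estimate on a box}
Divide $[0,\infty)$ into $[0,1/T]$, the dyadic intervals between $1/T$ and $1$, and the unit intervals beyond $1$. A \emph{box} $E$ is obtained by restricting each $x_i$ to one such interval $[a_i,a_i+h_i]$. Let $|E|$ be its distance from $0$. Put $h_*=\max h_i$ and $S=Th_*$.

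\begin{proposition}\label{box}
For $1+1/\theta<p\leq2$ there is $\delta>0$ such that
\[
\big\|\sup_{H\in E}|\sigma_HQ_Tf|\big\|_p\lesssim S^{-\delta}e^{-\delta|E|}\|f\|_p.
\]
\end{proposition}

In type $A$ the proof uses the following estimate with one parameter, which we prove in Section \ref{typeA}.

\begin{proposition}\label{line}
Let $\Sigma$ have type $A$, with $m\geq2$. Let $i_0\in\{1,r\}$, and let $H'$ be dominant with $i_0$-th coordinate $0$. Let $a>0$, $h=\min(1,a)$, $S=Th>1$, and put $H_s=H'+s\omega_{i_0}$ for $s\in[a-h/2,a+3h/2]$. For $p_G<p\leq2$ there is $\delta>0$ such that
\[
\big\|\sup_s|\sigma_{H_s}Q_Tf|\big\|_p\lesssim S^{-\delta}e^{-\delta|H_a|}\|f\|_p.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{box}]
Parametrize $E$ by $z\in[0,1]^r$, putting $x_i=a_i+h_iz_i$ if $a_i>0$ and $x_i=z_i^2/T$ if $a_i=0$. Let $\chi$ be a smooth cutoff equal to $1$ on $[0,1]^r$ and supported in $(-1/2,3/2)^r$. Then $H(z)$ is dominant on its support. Put $u(z)=\chi(z)\sigma_{H(z)}Q_Tf$.

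By Proposition \ref{symbol}, the $w$-th term of $\chi(z)\varphi_\lambda(e^{2H(z)})$ has Fourier transform in $z$ bounded by a constant times
\begin{equation}\label{FT}
(1+|\nu|/T)^{C_N}e^{-c|E|}\Omega_w(h,t)^{-1/2}(1+|\zeta-\zeta_w|)^{-N},\qquad\zeta_w=(2h_i\ip{\omega_i}{w\nu})_i.
\end{equation}
The quadratic coordinates are harmless, because their part of the phase has derivatives $O(|\nu|/T)$.

Fix a small $\eps>0$. After multiplication by $\hat Q_T$, the parameters with $\max t_j>S^\eps T$ contribute $O(S^{-N}e^{-c|E|})$ to all $L^2$ bounds below. For the others, round each $t_j$ up to the nearest $\bar t_j$ of the form $S^{l\eps}/h_*$, with $l\geq0$ an integer. There are $O_\eps(1)$ pairs $(\bar t,w)$, and $\Omega_w(h,\bar t)\lesssim S^{C\eps}\Omega_w(h,t)$. To each pair we attach a symmetric convex body that contains the $S^\eps$-neighborhood of all the corresponding $\zeta_w$.

If $(h,\bar t,w)$ is not critical, take the image of $[-2,2]^r$ under $(h_i\bar t_j\ip{\omega_i}{w\omega_j})$ and add $[-S^\eps,S^\eps]^r$. The volume of this zonotope is at most $CS^{r\eps}$ times the largest minor, the empty one included. By Lemma \ref{minor} it is $O(S^{C\eps}\Omega_w(h,t)^{1/\theta})$.

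If $(h,\bar t,w)$ is critical, Lemma \ref{roots}(3) gives $i_0\in\{1,r\}$ and $j_0$ with $\ip{\omega_{i_0}}{w\omega_{j_0}}\neq0$, such that $h_i<h_{i_0}$ and $h_it_j\leq1$ for $i\neq i_0$, $j\neq j_0$. The vector $\mathbf e=(h_i\ip{\omega_i}{w\omega_{j_0}})_i$ satisfies $|\mathbf e_{i_0}|\asymp|\mathbf e|$. Subtract from $\zeta_w$ the multiple of $\mathbf e$ with the same $i_0$-th entry. The remainder is $O(1)$. So in this case we take a tube along $\R\mathbf e$ of radius $CS^\eps$ and length $CS^{1+\eps}$.

List the tubes first, and then the zonotopes in order of increasing volume. Let $\mathcal V_a$ be the volume of the $a$-th body. Using John's ellipsoid, choose a smooth function $\psi_a$ equal to $1$ on this body and supported in a bounded dilate, with $\|\check\psi_a\|_1\lesssim1$. Let $u_a$ and $u_\infty$ be obtained from $u$ by the Fourier multipliers $\psi_a\prod_{b<a}(1-\psi_b)$ and $\prod_b(1-\psi_b)$ in $z$. These are Fourier transforms of measures of mass $O_\eps(1)$, and $u=\sum u_a+u_\infty$.

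Suppose the $a$-th body is a zonotope. Terms whose body comes earlier contribute $O(S^{-N}e^{-c|E|})$ to $u_a$, by \eqref{FT}. For the other terms $\Omega_w(h,t)\gtrsim S^{-C\eps}\mathcal V_a^\theta$. Lemma \ref{roots}(1) also gives $\Omega_w(h,t)\gtrsim1+h_*|\nu|$. By \eqref{mult} and the spectral theorem,
\[
\|u_a\|^2_{L^2(\R^r\times Y)}\lesssim S^{C\eps}e^{-2c|E|}\min(\mathcal V_a^{-\theta},S^{-1})\|f\|_2^2.
\]
Trivially $\|u_a\|_{L^1(\R^r\times Y)}\lesssim\|f\|_1$. Interpolation and Bernstein's inequality in $z$ give
\[
\big\|\sup_z|u_a|\big\|_p\lesssim\mathcal V_a^{1/p}\big(S^{C\eps}e^{-2c|E|}\min(\mathcal V_a^{-\theta},S^{-1})\big)^{1/p'}\|f\|_p.
\]
Put $\kappa=1/((p-1)\theta)<1$. The minimum is at most $\mathcal V_a^{-\theta\kappa}S^{\kappa-1}$, so the powers of $\mathcal V_a$ cancel. For small $\eps$ this is the desired bound.

Every body precedes $u_\infty$. Hence the $z$-derivatives of $u_\infty$ up to any fixed order have $L^2$ norm $O(S^{-N}e^{-c|E|}\|f\|_2)$ and $L^1$ norm $O(S^C\|f\|_1)$. Interpolation and Sobolev's inequality dispose of this term.

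Finally, suppose the $a$-th body is a tube. Write $z=(z_{i_0},z')$. Since $|\mathbf e_{i_0}|\asymp|\mathbf e|$, we have $\int|\check\psi_a|\,dz_{i_0}\lesssim S^{C\eps}$ for every $z'$. Therefore
\[
\sup_z|u_a|\lesssim\sup_z|\check\psi_a*u|\lesssim S^{C\eps}\int\sup_{z_{i_0}}|u(z_{i_0},z')|\,dz',
\]
and Proposition \ref{line} applies for each $z'$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(1) and Theorem \ref{erg}}
Let $1+1/\theta<p\leq2$. We first restrict $H$ to an arbitrary finite set, and obtain bounds independent of that set.

On the region $\max x_i\geq1$ we use $f-\cE f=\sum_TQ_T\tilde Q_Tf$. This region is covered by boxes with $S=T$, and $O(\log^r2T)$ of them meet each unit cube. Summing Proposition \ref{box} gives the bound of Theorem \ref{erg} for these $H$.

For dyadic $h\leq1/2$, let $\cM_h$ be the maximal operator over $h\leq\max x_i\leq2h$. Let $\mathcal N<\infty$ be the norm of $\sup_h\cM_h$ on $L^p$. Write
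\[
f=(I-R_{1/h})f+\sum_{S\geq2}Q_{S/h}\tilde Q_{S/h}f.
\]
By the parabolic Harnack inequality \cite{LY}, $\cM_h(I-R_{1/h})f\lesssim\sup_se^{s\Delta}|f|$. For fixed $S$, consider the map $(f_h)_h\mapsto(\cM_hQ_{S/h}f_h)_h$. By Proposition \ref{box}, applied to $O(\log^r2S)$ boxes, its norm on $L^p(\ell^p)$ is $O(S^{-\delta})$ for some $\delta>0$. By positivity and \eqref{LP}, its norm on $L^p(\ell^\infty)$ is $O(\mathcal N)$. So its norm on $L^p(\ell^2)$ is $O(S^{-\delta p/2}\mathcal N^{1-p/2})$. Now \eqref{LP} gives $\mathcal N\lesssim1+\mathcal N^{1-p/2}$, whence $\mathcal N\lesssim1$. Interpolation with $L^\infty$ covers $p>2$.

It remains to pass to the supremum over all $g$. For $f\in C_c(G)$ this is immediate. Monotone limits and outer regularity then show that a null set in $G$ is negligible for all the averages at almost every point. By density, if $f\in L^p_{\mathrm{loc}}(G)$, then $g\mapsto\sigma_gf(x)$ is defined and continuous for almost every $x$. Apply this to $g\mapsto f(yg)$ and use Fubini's theorem. The same continuity follows in every action, so the supremum may be taken over a countable set. \qed

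\section{Groups of type $A$}\label{typeA}

\subsection{Setting}
Let $\F$ be the complex numbers, quaternions or octonions, so that $\dim\F=m$. Let $\cJ$ be the Jordan algebra of Hermitian matrices of size $r+1\geq3$ over $\F$, with unit $\one$. We identify $\cJ$ with its dual by the trace form, and refer to \cite{FK} for the facts below.

The group $\tilde G=\R\times G$ acts linearly on $\cJ$, with $b\in\R$ acting by $e^b$. It is transitive on the positive definite cone. We identify $X$ with the hypersurface $\det Z=1$ in this cone, and $o$ with $\one$. The infinitesimal action at $\one$ identifies $\R\oplus\fp$ with $\cJ$, and $\R\oplus\fa$ with the diagonal matrices.

Let $\cC$ be the cone of elements of rank at most one. If $\tau\neq0$, then
\[
\xi=\begin{pmatrix}\tau&\eta^*\\ \eta&\zeta\end{pmatrix}\in\cC\iff\tau\zeta=\eta\eta^*,\qquad\eta\in\F^r.
\]
Away from $0$, the map $\eta\mapsto\eta\eta^*$ is a fibration onto its image with fibers $S^{m-1}$. The quadratic forms vanishing on $\cC$ form a $\tilde G$-invariant space whose common zero set is $\cC$. Fix a basis $\mathsf q_l$ of this space, orthonormal for a $K$-invariant inner product.

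We keep the notation of Proposition \ref{line}. We write $\lessapprox$ for an inequality that holds up to a factor $C_\eps S^\eps$ for every $\eps>0$.

\subsection{Preparations}
Let $\varsigma$ be the surface measure of $h^{-1}(X-\one)$, multiplied by a fixed smooth cutoff to a small ball about $0$. For a function $v$ on $\cJ$ and dyadic $R\geq1$, let $v_R$ be its Littlewood--Paley piece with frequencies $|\xi|\asymp R$, or $|\xi|\lesssim1$ if $R=1$.

\begin{lemma}\label{L4}
Let $v\in C_c^\infty(\cJ)$. Suppose that the average of $|v|^2$ over every ball of radius $\varrho\leq1$ is at most $M\varrho^{-m-1}$. Then
\[
\int|v_R|^4d\varsigma\lesssim(\log2R)^6R^mM\Big(\|v_R\|_2^2+R^{-2}\sum_l\|\mathsf q_l(\partial)v_R\|_2^2\Big).
\]
\end{lemma}

\begin{proof}
The hypothesis passes to $v_R$. Use a finite conic partition of unity. In a sector near $\cC$ we may assume, after applying an element of $K$ and a sign, that $\tau\asymp R$. There we decompose smoothly into the regions $|\zeta-\eta\eta^*/\tau|\asymp d$, for dyadic $1\leq d\lesssim R$, where $d=1$ includes all smaller values. For the other sectors, and for $R=1$, put $d=R$. If $u$ is one of the $O(\log2R)$ resulting pieces, then $d^2\|u\|_2^2$ is bounded by a constant times the bracket in the statement. So it suffices to prove
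\begin{equation}\label{two}
\int|u|^4d\varsigma\lesssim d\,\|u\|_4^4,\qquad\|u\|_4^4\lesssim(\log2R)^2R^mMd\,\|u\|_2^2.
\end{equation}
If $d\asymp R$, both are clear: $\varsigma$ smoothed at scale $1/R$ is $O(R)$, and $\|u\|_\infty^2\lesssim MR^{m+1}$. Assume $d\ll R$.

The spectrum of $|u|^4$ lies within $O(d)$ of the differences of two positive semidefinite matrices of rank at most $2$. Since $r+1\geq3$, no such difference is definite. The normals to the support of $\varsigma$ are close to $\pm\one$. Hence $\hat\varsigma$ decays rapidly outside a narrow cone about $\R\one$, uniformly in $h$. This cone meets the spectrum of $|u|^4$ only in a ball of radius $O(d)$. As $\varsigma$ smoothed at scale $1/d$ is $O(d)$, the first inequality in \eqref{two} follows.

For the second, decompose $u$ smoothly in $\eta/\tau\in\F^r$ at a dyadic scale $s_0\asymp(d/R)^{1/2}$. For a dyadic cube $I\subset\F^r$ of side $s\geq s_0$, let $u_I$ be the sum of the pieces indexed by points of $I$. Whitney's decomposition gives $u^2=\sum_s\sum_{I\sim I'}u_Iu_{I'}$. Here $I,I'$ have side $s$, and their supports in $\eta/\tau$ are at distance $\asymp s$, or $\lesssim s$ when $s=s_0$. For fixed $s$, the spectra of these products have bounded overlap, as one sees from the coordinate $\eta/\tau$.

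Fix $I\sim I'$ and $a_0\in I$, and make the linear change of frequency variables
\[
(\tau,\eta,\zeta)\mapsto d^{-1}\big(s^2\tau,\ s(\eta-\tau a_0),\ \zeta-a_0\eta^*-\eta a_0^*+\tau a_0a_0^*\big).
\]
In the new variables both spectra satisfy $\tau\asymp R':=Rs^2/d\gtrsim1$, $|\eta|\lesssim R'$ and $\zeta=\eta\eta^*/\tau+O(1)$. The multipliers that produce $u_I,u_{I'}$ from $v_R$ have bounded derivatives of all orders, since the cutoffs at scale $s_0$ now vary on the scale $R'^{1/2}$. Such multipliers are bounded on $L^2$ with the weights $(1+|Z-Z_0|)^{-N}$.

Tile the new physical space by unit cubes $U$. Choose translates $\phi_U$ of a Schwartz function with small Fourier support such that $|\phi_U|\geq1$ on $U$. In the original variables, $U$ is a boundedly sheared box with one side $s^2/d$ and all other sides at least $s/d$. Enlarge the short side to $s/d$ and apply the hypothesis with $\varrho=s/d$. With the weighted bound above, we obtain
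\begin{equation}\label{dens}
|U|^{-1}\|\phi_Uu_I\|_2^2\lesssim s^{-1}M(d/s)^{m+1}.
\end{equation}
We claim also that
\begin{equation}\label{bil}
\|\phi_U^2u_Iu_{I'}\|_2^2\lesssim R'^m|U|^{-1}\|\phi_Uu_I\|_2^2\|\phi_Uu_{I'}\|_2^2.
\end{equation}
Work in the new variables. By the Plancherel and Cauchy--Schwarz inequalities, we must show that a given frequency is a sum $\xi+\xi'$ of points of the two spectra for a set of $\xi$ of measure $O(R'^m)$. This is clear if $R'\lesssim1$. Otherwise $\eta_0=\eta/\tau-\eta'/\tau'$ has size $\asymp1$, and
\[
\frac{\eta\eta^*}\tau+\frac{\eta'\eta'^*}{\tau'}=\frac{(\eta+\eta')(\eta+\eta')^*}{\tau+\tau'}+\frac{\tau\tau'}{\tau+\tau'}\,\eta_0\eta_0^*.
\]
Once $\xi+\xi'$ and $\tau$ are fixed, $\eta_0\eta_0^*$ is determined up to $O(1/R')$. Then $\eta$ lies within $O(1)$ of an $(m-1)$-sphere of radius $O(R')$, and $\zeta$ is determined by $\eta$ up to $O(1)$. Integration in $\tau$ proves \eqref{bil}.

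Combine \eqref{dens} with \eqref{bil}, and sum over $U$ and $I\sim I'$. The terms of scale $s$ in $u^2$ have squared $L^2$ norm
\[
\lesssim(Rs^2/d)^mMd^{m+1}s^{-m-2}\|u\|_2^2=s^{m-2}R^mMd\,\|u\|_2^2.
\]
Since $m\geq2$, summation over $s$ proves \eqref{two}.
\end{proof}

The next lemma verifies the hypothesis of Lemma \ref{L4}. From now on we allow $s\in[a-3h/4,a+2h]$.

\begin{lemma}\label{morrey}
Let $g_j$ be finitely many functions on $X$ with $\sum|g_j|\leq1$, and put $u=\sum_jQ_T\sigma^*_{H_{s_j}}g_j$. The average of $|u|^2$ over any ball of radius $\varrho\lesssim h$ is $\lessapprox S^{1-m}(h/\varrho)^{m+1}$.
\end{lemma}

\begin{proof}
The fundamental theorem of calculus gives, in every action,
\begin{equation}\label{L1}
\big\|\sup_s|\sigma_{H_s}Q_Tf|\big\|_1\lesssim S\|f\|_1.
\end{equation}
So $|u|\lesssim S$, which settles $\varrho\leq1/T$. Let $\varrho\geq1/T$. By duality, it suffices to show for $f$ supported in a ball $\mathcal B$ of radius $\varrho$ that
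\begin{equation}\label{dual}
\big\|\sup_s|\sigma_{H_s}Q_Tf|\big\|_1\lessapprox S^{(1-m)/2}\big((h/\varrho)^{m+1}|\mathcal B|\big)^{1/2}\|f\|_2.
\end{equation}

Let $\alpha$ be the $i_0$-th simple root. Let $G_\alpha$ be the rank one subgroup generated by $\fg_{\pm\alpha}$, and put $K_\alpha=K\cap G_\alpha$. The orbit $K_\alpha e^{2H_s}o$ is a round $m$-sphere of radius $\asymp s$ in a totally geodesic hyperbolic space. Let $\mathcal O$ be the set of $k\in K_\alpha$ that move $e^{2H_a}o$ by at most $h$. For every $s$, the set $\mathcal Oe^{2H_s}o$ is a spherical cap of diameter $\asymp h$.

Let $\mathcal A_s$ be the average of $\pi(ke^{2H_s})$ over $k\in\mathcal O$. Then $\sigma_{H_s}Q_Tf$ is the $K$-average of the function $\mathcal A_sQ_Tf$ on $G$. So we may replace $\sigma_{H_s}$ by $\mathcal A_s$ in \eqref{dual}.

Two points of a cap at distance $d$ have relative position conjugate to a multiple of $\omega_1+\omega_r$. Apply Proposition \ref{symbol} with $T=1+|\nu|$, and Lemma \ref{roots}(1),(3) with $U=\R\omega_1+\R\omega_r$. At least two roots contribute, so $\varphi_\lambda$ is $O((1+d|\nu|)^{-m})$ at this position. Its average over pairs of points of the cap is $O((1+h|\nu|)^{-m}\log(2+h|\nu|))$.

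By the spectral theorem and \eqref{mult}, $\|\mathcal A_sQ_Tf\|_2\lessapprox S^{-m/2}\|f\|_2$. The $N$-th derivative in $s$ has norm $O(T^N\|f\|_2)$. By the Landau--Kolmogorov inequality with $N$ large, the first derivative has norm $\lessapprox TS^{-m/2}\|f\|_2$. Hence
\[
\big\|\sup_s|\mathcal A_sQ_Tf|\big\|_2\lessapprox S^{(1-m)/2}\|f\|_2.
\]
The union of the caps over all $s$ is covered by $O((h/\varrho)^{m+1})$ balls of radius $\varrho$. Consider the $g\in G$ that move this union to meet the $S^\eps/T$-neighborhood of $\mathcal B$, where the neighborhood has radius at most $1$. They form a set of measure $O(S^{C\eps}(h/\varrho)^{m+1}|\mathcal B|)$. On this set we use the Cauchy--Schwarz inequality. Its complement contributes $O(S^{-N}\|f\|_1)$, by the Gaussian bounds and the argument for \eqref{L1}. This proves \eqref{dual}.
\end{proof}

\subsection{Proof of Proposition \ref{line}}
Let $Y_0\subseteq Y$ be $K$-invariant and of finite measure. Let $g_j$ be finitely many $K$-invariant functions with $\sum|g_j|\leq1_{Y_0}$. We shall prove
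\begin{equation}\label{goal}
\Big\|\sum_jQ_T\sigma^*_{H_{s_j}}g_j\Big\|_4^4\lessapprox S^{2-m}\mu(Y_0).
\end{equation}
By duality, the maximal operator then has weak type $(4/3,4/3)$ with constant $\lessapprox S^{(2-m)/4}$. Its $L^2$ norm is $O(S^{(1-m)/2}e^{-c|H_a|})$, by Proposition \ref{symbol}, \eqref{mult} and Sobolev's inequality. For $m=2$, interpolation between these proves the proposition. For $m>2$, first interpolate with \eqref{L1}. This gives the bound $\lessapprox S^{1-(m+2)/p'}$ for $1<p<4/3$, and the exponent is negative when $p>p_G$. Then interpolate with the $L^2$ bound.

To prove \eqref{goal}, we extend its left side to the cone. Since $i_0\in\{1,r\}$, there is $\varpi\in\R\omega_{i_0}$ such that $(1,\varpi)\in\R\oplus\fa$ corresponds to a multiple of a diagonal matrix unit $\mathbf c$. With a cutoff $\chi$ of small support and $\chi(0)=1$, put
\[
u(b,y)=\chi(b/h)\sum_jQ_T\sigma^*_{H_{s_j}+b\varpi/2}\,g_j(y).
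\]
The group $\tilde G$ acts on $\R\times Y$, which we equip with the measure $h^{-1}db\,d\mu$. Let $D_l$ be the symmetrization of $\mathsf q_l$ in the enveloping algebra of $\tilde G$, and let $D$ be any fixed element of degree $N$. We claim that
\begin{equation}\label{L2}
\|h^NDu\|_2^2\lesssim S^{2N+1-m}\mu(Y_0),\qquad\sum_l\|h^2D_lu\|_2^2\lesssim S^{3-m}\mu(Y_0).
\end{equation}
Thus the second order operators $D_l$ cost only one derivative.

Let $\mathsf p(\tilde\nu)$ be the eigenvalue of the $K$-invariant element $\sum D_l^*D_l$ at the parameter $\iu\tilde\nu$, where $\tilde\nu$ is a diagonal matrix. This polynomial has degree $4$ and is nonnegative for real $\tilde\nu$. Its leading part is $\sum\mathsf q_l^2$, which vanishes to second order on the coordinate axes. Nonnegativity on the axes also excludes the monomials $\tilde\nu_i^3$. So $\mathsf p$ has degree at most $2$ in each variable. If $\nu'\geq\nu''$ are the two largest of the $|\tilde\nu_i|$, it follows that
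\begin{equation}\label{poly}
h^2|\mathsf p(\tilde\nu+\xi)|^{1/2}\lesssim(1+h|\xi|)^2(1+h\nu')(1+h\nu'')\quad\text{for all complex }\xi.
\end{equation}

Consider the operator $g\mapsto\chi(b/h)Q_T\sigma^*_{H_s+b\varpi/2}\,g$ for one value of $s$. By Proposition \ref{symbol}, the $w$-th term of its multiplier is $\hat Q_T(\lambda)e^{-\iu b\ip{w\nu}\varpi}$ times a bump function of $b/h$ of size $(1+|\nu|/T)^C\Omega_w^{-1/2}$. As a function on $\tilde G$, this term therefore has spectral parameter
\[
\tilde\nu=(-\ip{w\nu}\varpi,\ w\nu),
\]
up to a shift $\xi$ of size $O(1/h)$ with rapidly decaying tails. This $\tilde\nu$ annihilates $(1,\varpi)$, so its entry at $\mathbf c$ is zero. Its other entries are then, up to a constant and signs, the values on $w\nu$ of the roots that do not vanish on $\omega_{i_0}$. Hence
\[
\Omega_w^{1/2}\gtrsim(1+h\nu')^{m/2}(1+h\nu'')^{m/2},\qquad\nu'\asymp|\nu|.
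\]
Since $2\leq m\leq8$, \eqref{poly} and \eqref{mult} show that our operator followed by $h^2D_l$ has $L^2$ norm $O(S^{1-m/2})$. Followed by $h^ND$, it has norm $O(S^{N-m/2})$. A derivative in $s$ costs a factor $T$. Sobolev's inequality in $s$, applied to the adjoints, loses $S^{1/2}$ and proves \eqref{L2}.

For $y\in Y$, define a function on the cone by $u^y(e^bg\cdot\one)=u(b,yg)$. Put $v^y(Z)=\chi_1(Z)u^y(\one+hZ)$, where $\chi_1$ is a cutoff of small support equal to $1$ on the support of $\varsigma$. The span of the $\mathsf q_l$ is $\tilde G$-invariant. Hence near $\one$ each $\mathsf q_l(\partial)$ is a bounded combination of the left invariant operators $D_{l'}$ and of operators of lower order. So \eqref{L2} gives
\begin{equation}\label{L2y}
\begin{aligned}
\int_Y\|\partial^\gamma v^y\|_2^2\,d\mu&\lesssim S^{2|\gamma|+1-m}\mu(Y_0),\\
\int_Y\|\mathsf q_l(\partial)v^y\|_2^2\,d\mu&\lesssim S^{3-m}\mu(Y_0).
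\end{aligned}
\end{equation}
Apply Lemma \ref{morrey} for each $b$ to the functions $g\mapsto g_j(yg)$. It shows that $v^y$ satisfies the hypothesis of Lemma \ref{L4} with $M\lessapprox S^{1-m}$. For $R\leq S^{1+\eps}$, that lemma and \eqref{L2y} give
\[
\int_Y\int|v^y_R|^4d\varsigma\,d\mu\lessapprox R^mS^{1-m}(S^{1-m}+R^{-2}S^{3-m})\mu(Y_0)\lesssim S^{2-m+C\eps}\mu(Y_0).
\]
For larger $R$, the first bound in \eqref{L2y} with $|\gamma|$ large gives $O(R^{-N}\mu(Y_0))$ instead. By invariance of $\mu$, the integral $\int_Y\int|v^y|^4d\varsigma\,d\mu$ is comparable to $\|u(0,\cdot)\|_4^4$. Summing over $R$ proves \eqref{goal}. \qed

\section{Sharpness}

We prove Theorem \ref{main}(2) by three examples.

\subsection{The exponent $n/(n-r)$}
This is an adaptation of Stein's example, and it applies to every $G$. Let $f(z)=d(z,o)^{r-n}/|\log d(z,o)|$ for $d(z,o)<1/2$, and let $f=0$ elsewhere. Then $f\in L^p(X)$ for $p\leq n/(n-r)$. If $x$ is in regular position relative to $o$, the orbit of $o$ under the stabilizer of $x$ has dimension $n-r$. The average of $f$ over this orbit is infinite.

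\subsection{Type $A$ with $m=1$}
Use the matrix model of Section \ref{typeA}, now with $\F=\R$ allowed. For $x\in X$ and $0<\varrho<1$, the matrices
\begin{equation}\label{orb}
Z(\mathbf c)=\varrho\,x^{1/2}\big(\one+(\varrho^{-r-1}-1)\mathbf c\big)x^{1/2}
\end{equation}
form an orbit of the stabilizer of $x$. Here $\mathbf c$ runs over the projective space of idempotents of rank one.

Let $\F=\R$. Put $f(Z)=|Z_{11}-\frac12|^{-1/2}/\big|\log|Z_{11}-\frac12|\big|$ on the part of a large ball where $|Z_{11}-\frac12|<\frac12$, and $f=0$ elsewhere. Then $f\in L^2(X)$. For $x$ near $\one$, take $\varrho=1/(2x_{11})$ and write $\mathbf c=vv^*$. Then $Z_{11}-\frac12$ is a nonzero multiple of the square of a linear form in $v$, so the average of $f$ diverges.

\subsection{Type $A$ with $m\geq2$}
Let $X_\delta$ be the set of matrices in a large fixed ball of $X$ that have two eigenvalues within $\delta$ of $\frac12$. As $r+1\geq3$, two eigenvalues are independent coordinates on $X$. The Jacobian in polar coordinates contains the $m$-th power of their difference, so $|X_\delta|\lesssim\delta^{m+2}$. Hence
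\[
f=\sum_{j\geq1}j^{-1}2^{j(m+1)}1_{X_{2^{-j}}}
\]
is $K$-invariant and belongs to $L^p$ for $p\leq(m+2)/(m+1)$.

Let $x$ be near $\one$ and have distinct eigenvalues. We may assume that $x=\operatorname{diag}(d_1,\dots,d_{r+1})$ with $d_2<d_1<d_3<\cdots$. Take $\varrho=1/(2d_1)$ in \eqref{orb}. The idempotents $\mathbf c$ with zero first row form a connected submanifold of codimension $m$. On it $Z(\mathbf c)=\frac12\oplus Z'(\mathbf c)$.

The least eigenvalue of $Z'(\mathbf c)$ is a Lipschitz function of $\mathbf c$. It is greater than $\frac12$ at the second diagonal matrix unit and less than $\frac12$ at the third. Hence it lies within $\delta/2$ of $\frac12$ on a part of the submanifold of measure $\gtrsim_x\delta$. Thickening this part in the $m$ normal directions, we find that $X_\delta$ occupies a proportion $\gtrsim_x\delta^{m+1}$ of the orbit. The average of $f$ is therefore $\gtrsim_x\sum_j1/j=\infty$. \qed

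\begin{thebibliography}{99}
\bibitem{ALTV} J. Adams, M. van Leeuwen, P. Trapa and D. Vogan, \emph{Unitary representations of real reductive groups}, Ast\'erisque 417 (2020); arXiv:1212.2192.
\bibitem{Bo} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Analyse Math. 47 (1986).
\bibitem{BMMP} F. Brumley, S. Marshall, J. Matz and C. Peterson, \emph{Quantum ergodicity in the Benjamini--Schramm limit for locally symmetric spaces}, arXiv:2604.01075.
\bibitem{Cl} J.-L. Clerc, \emph{Le comportement \`a l'infini des fonctions de Bessel g\'en\'eralis\'ees, II}, Adv. Math. 66 (1987).
\bibitem{Co} M. Cowling, \emph{Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, in Lecture Notes in Math. 739, Springer, 1979.
\bibitem{CN} M. Cowling and A. Nevo, \emph{Uniform estimates for spherical functions on complex semisimple Lie groups}, Geom. Funct. Anal. 11 (2001).
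\bibitem{DKV} J. J. Duistermaat, J. A. C. Kolk and V. S. Varadarajan, \emph{Functions, flows and oscillatory integrals on flag manifolds and conjugacy classes in real semisimple Lie groups}, Compositio Math. 49 (1983).
\bibitem{FK} J. Faraut and A. Kor\'anyi, \emph{Analysis on symmetric cones}, Oxford University Press, 1994.
\bibitem{HHH} P. Harris, J. Hou and X. Huang, \emph{Higher rank spectral projector estimates and a Stein--Tomas restriction theorem}, arXiv:2610.29721.
\bibitem{He} S. Helgason, \emph{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.
\bibitem{Io} A. D. Ionescu, \emph{Fourier integral operators on noncompact symmetric spaces of real rank one}, J. Funct. Anal. 174 (2000).
\bibitem{KM} S. Klainerman and M. Machedon, \emph{Space-time estimates for null forms and the local existence theorem}, Comm. Pure Appl. Math. 46 (1993).
\bibitem{Kn} A. W. Knapp, \emph{Representation theory of semisimple groups}, Princeton University Press, 1986.
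\bibitem{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).
\bibitem{Li} X. Li, \emph{An estimate for spherical functions on $\mathrm{SL}(3,\R)$}, Israel J. Math. (2025); first posted on arXiv in October 2019.
\bibitem{LZ} X. Li and Y. Zhang, \emph{Rootwise estimates for Weyl alternants}, arXiv:2609.32214.
\bibitem{MNS} G. A. Margulis, A. Nevo and E. M. Stein, \emph{Analogs of Wiener's ergodic theorems for semisimple Lie groups II}, Duke Math. J. 103 (2000).
\bibitem{Ma} S. Marshall, \emph{$L^p$ norms of higher rank eigenfunctions and bounds for spherical functions}, J. Eur. Math. Soc. 18 (2016).
\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Differentiation in lacunary directions}, Proc. Nat. Acad. Sci. USA 75 (1978).
\bibitem{Ne} A. Nevo, \emph{Pointwise ergodic theorems for actions of groups}, in Handbook of Dynamical Systems 1B, Elsevier, 2006.
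\bibitem{NS} A. Nevo and E. M. Stein, \emph{Analogs of Wiener's ergodic theorems for semisimple groups I}, Ann. of Math. 145 (1997).
\bibitem{Ro} D. W. Robinson, \emph{Elliptic operators and Lie groups}, Oxford University Press, 1991.
\bibitem{RdF} J. L. Rubio de Francia, \emph{Maximal functions and Fourier transforms}, Duke Math. J. 53 (1986).
\bibitem{St70} E. M. Stein, \emph{Topics in harmonic analysis related to the Littlewood--Paley theory}, Princeton University Press, 1970.
\bibitem{St76} E. M. Stein, \emph{Maximal functions. I. Spherical means}, Proc. Nat. Acad. Sci. USA 73 (1976).
\bibitem{TVV} T. Tao, A. Vargas and L. Vega, \emph{A bilinear approach to the restriction and Kakeya conjectures}, J. Amer. Math. Soc. 11 (1998).
\end{thebibliography}

\end{document}
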